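\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\cS}{{\cal S}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cM}{{\cal M}}
\newcommand{\patt}{\mathbf{Patt}}

\begin{document}

\title{The Number of Stacks in Series Needed to Sort a Permutation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f(N)$ be the least number of stacks in series that can sort every permutation
of length $N$. Knuth showed that $f(N)$ lies between about $\frac12\log_2N$ and
$\log_2N$, and asked for its true rate of growth. We prove that
\[ f(N)=\log_2N+O\big((\log N\log\log N)^{2/3}\big), \]
and that all but an exponentially small fraction of permutations need this many stacks.
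The reason is that the permutations sortable by $k$ stacks in series have growth rate
$2^{k+o(k)}$. We obtain corresponding results for any finite bank of stacks, queues
and deques. For example, the number of deques in series that are needed is asymptotic
to $\log_3N$.
\end{abstract}

\section{Introduction and Statement of Results}
\label{sec-intro}

The subject of this paper is the sorting power of a line of stacks. Sorting machines
of this kind, studied by Knuth \cite{knuth1,knuth3} and Tarjan \cite{tarjan}, gave rise
to much of the theory of pattern-avoiding permutations; see the survey of B\'ona
\cite{bona} and the book of Kitaev \cite{kitaev}. We first describe the problem and
what is known about it.

Write $\cS_N$ for the set of permutations of $1,\ldots,N$. Suppose that the entries of
$\sigma=\sigma_1\ldots\sigma_N$ wait, in this order, in front of a line of $k$ stacks.
A move pushes the next waiting entry onto the first stack, or transfers the top entry of
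a stack to the following stack, or sends the top entry of the last stack to the output.
We say that $\sigma$ is \emph{sortable by $k$ stacks in series} if some sequence of moves
produces the output $12\ldots N$. For example, one stack sorts $312$ but does not sort
$231$. Let $\cS_N^k$ be the set of such permutations, and define
\[
  f(N)\;:=\;\min\{k:\cS_N^k=\cS_N\},\qquad
  L_k\;:=\;\lim_{N\to\infty}|\cS_N^k|^{1/N}.
\]
(The limit exists by Lemma \ref{lem-basic} below.)

Knuth \cite[Section 2.2.1]{knuth1} showed that $|\cS^1_N|$ is a Catalan number, so that
$L_1=4$. It follows that $|\cS_N^k|\le 4^{kN}$, and hence that
$f(N)\ge\frac12\log_2N-O(1)$. He also showed that $\lceil\log_2N\rceil$ stacks suffice,
and he posed the true rate of growth of $f(N)$ as a research problem
\cite[Section 5.2.4, Exercises 19 and 20]{knuth3}. Albert, Atkinson and Linton \cite{aal}
proved that $L_2\le 13.374$, which raises the constant $\frac12$ above $0.53$. The best
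leading constants known to us are the following; the lower one is due to Schaeffer.

\begin{thm}
\label{thm-old}
\cite{knuth3,schaeffer}
As $N\to\infty$,
\[
   0.561\,\log_2N-O(1)\;\le\; f(N)\;\le\;\lceil\log_2N\rceil .
\]
\end{thm}

These lower bounds come from the inequality $f(N)\ge k\log N/\log L_k-O(1)$, together with
an estimate of $L_k$ for a small value of $k$. Such estimates are difficult, and even $L_2$
is not known. Our goal is to find the leading constant by studying $L_k$ for large $k$,
where it turns out that no exact enumeration is required.

\begin{thm}
\label{thm-main}
There is a constant $C$ such that, for all sufficiently large $N$, at most $2^{-N}N!$
permutations in $\cS_N$ can be sorted by
\[ \log_2N-C(\log N\log\log N)^{2/3} \]
or fewer stacks in series. Moreover,
\[
   \lim_{N\to\infty}\frac{f(N)}{\log_2N}\;=\;1
   \qquad\hbox{and}\qquad
   \lim_{k\to\infty}L_k^{1/k}\;=\;2 .
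\]
\end{thm}

\begin{rem}
Theorem \ref{thm-main} answers Knuth's question to first order. We have not optimized the
error term, and we do not know whether $\log_2N-f(N)$ is bounded.
\end{rem}

\begin{rem}
The lower bound holds for every acyclic network of stacks, as considered by Tarjan
\cite{tarjan}. Number the stacks of the network so that entries always move to higher
numbers. A line of stacks then imitates the network by pushing and immediately popping an
entry at each stack that it skips.
\end{rem}

The base 2 appears because the output of a stack can be fed from two places at once:
the stored entries, and the entries passing straight through. Theorem \ref{thm-gen} makes
this precise in a wider setting.

\begin{defi}
A \emph{container} is a linear list with two ends. Each end may be designated as an
\emph{entry}, an \emph{exit}, both or neither, and there must be at least one entry and at
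least one exit. A \emph{device} $D$ is a finite nonempty collection of containers. If $D$
has $a$ entries and $b$ exits in all, then its \emph{branching number} is
\[ d\;:=\;1+\max(a,b). \]
\end{defi}

From now on we call the objects being sorted \emph{items}.

\begin{defi}
A \emph{pass} through $D$ transfers a sequence of items from the input to the output, using
moves of three kinds: insert the next input item at an entry; remove the item at an exit and
append it to the output; or append the next input item directly to the output (a
\emph{bypass}). Let $\cS_N^k(D)$ be the set of permutations in $\cS_N$ that can be sorted by
$k$ successive passes, and let $L_k(D):=\lim_{N\to\infty}|\cS_N^k(D)|^{1/N}$.
\end{defi}

The bulk of the paper is devoted to the upper bound in part (a) of the next result.

\begin{thm}
\label{thm-gen}
Let $D$ be a device with branching number $d$.
\\
(a) For every $k\ge2$,
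\begin{equation}
\label{eq-gen}
   d^{\,k}\;\le\;L_k(D)\;\le\;d^{\,k+100(k\log_2k)^{2/3}} .
\end{equation}
(b) Every permutation in $\cS_N$ can be sorted in $\lceil\log_dN\rceil$ passes. There is an
absolute constant $C$ such that, for all sufficiently large $N$, at most $2^{-N}N!$ of them can
be sorted in $\log_dN-C(\log N\log\log N)^{2/3}$ or fewer passes.
\end{thm}

\begin{rem}
\label{rem-ex}
(a) A stack has $d=2$, a deque has $d=3$, and $p$ stacks in parallel have $d=p+1$. For all of
these, a bypass is the same as an insertion followed at once by a removal.
\\
(b) A single queue (with bypass) has $d=2$, and one pass through it sorts exactly the
$321$-avoiding permutations. Thus almost every permutation needs $(1-o(1))\log_2N$ factors
when it is written as a product of $321$-avoiding permutations. Comparing the lengths of
longest decreasing subsequences gives only half of this.
\end{rem}

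Our method borrows a counting device from the work of Madras and Pehlivan \cite{mp} on permutations avoiding
$12\ldots k$. For their upper bound they split off a decreasing set of points. They charge one
binomial coefficient for its positions, a second for its values, and an exponential factor for
a residual pattern. Their matching construction superimposes a decreasing set on a remainder
that stays close to the diagonal. A similar two-part structure appears in our setting.
Viewed at a suitable scale, almost all of an arbitrary pass consists of a part close to the
diagonal together with a few monotone sets. The two binomial coefficients explain why the
growth rates in \cite{mp} are squares, and $L_1=2^2$ is a square of the same kind. We show that
in a long succession of passes only one of the two factors has to be paid at each pass.

Some other ingredients are also familiar. Counting permutations through a coarse grid goes back
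to Klazar \cite{klazar}, and was used by Marcus and Tardos \cite{marcus} and Cibulka
\cite{cibulka}. Lemma \ref{lem-bundle}(\textit{iii}) reflects the known connection of stacks and
deques with planar graphs \cite{even,rosenstiehl}. The construction in Section \ref{sec-lower}
is Knuth's merging argument, adapted to a general device. None of our proofs depends on these
references.

The upper bound is proved in three steps, all in Section \ref{sec-upper}. First we show that the
items which stay in a device for a long time fall into few monotone sets. Next we divide each
intermediate ordering into $K$ equal strips. We show that over $m$ consecutive passes, most items
use only $O(d^mK)$ pairs of initial and final strips. Finally we encode a permutation by following
each item from strip to strip, several passes at a time. Section \ref{sec-lower} gives the lower
bound, and Section \ref{sec-conc} deduces the two theorems. Notation and elementary facts are
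collected in Section \ref{sec-prelim}.

A railway picture may be helpful. A long train goes through $k$ yards, and an observer records only
which section of the train each car is in. In each yard a car takes one of $d$ tracks, and the
observer must note which one. The tracks are then interleaved to form the departing train. There
are many ways to do this, but their fine details rarely move a car to another section, so the
observer can ignore them. The order of the cars inside each section is recorded only once, after
the last yard.

\subsection{Some Formalities and Preliminaries}
\label{sec-prelim}

We fix a device $D$ throughout, with $a$, $b$ and $d$ as above. Note that $d\ge2$ and
$a+b\le 2d-2$.

A pass with $N$ items has at most $2N$ moves, which we number by the \emph{times} $1,2,\ldots$.
An item $x$ leaves the input at a time $u(x)$ and reaches the output at a time $v(x)\ge u(x)$, with
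equality for a bypass. The \emph{input order} and the \emph{output order} of the pass are the
linear orders on the items given by $u$ and by $v$.

A \emph{schedule} is a succession of $k$ passes. It determines linear orders
$<_0,<_1,\ldots,<_k$ on the items, the $r$th pass having input order $<_{r-1}$ and output order
$<_r$. For a set $R$ of items and $r<s$, let $\patt_{r,s}(R)$ be the permutation obtained by listing
$R$ in the order $<_r$ and replacing each item by its rank within $R$ under $<_s$. The members of
$\cS_N^k(D)$ are exactly the permutations $\patt_{0,k}(E)$, where $E$ is the set of all $N$ items of
a schedule. Since a pass may bypass every item, $\cS_N^k(D)\subseteq\cS_N^{k+1}(D)$.

We shall need the following standard facts.

\begin{lem}
\label{lem-basic}
(\textit{i}) In any schedule, $\patt_{r,r+m}(R)\in\cS^m_{|R|}(D)$.
\\
(\textit{ii}) $|\cS_N^m(D)|\le(2d)^{2mN}$.
\\
(\textit{iii}) The limit $L_k(D)$ exists, and $|\cS_N^k(D)|\le L_k(D)^N$ for every $N$.
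\\
(\textit{iv}) For positive integers $Z$ and $S$, the number of sequences of $S$ nonnegative
integers with sum at most $Z$ is $\binom{Z+S}{S}\le\big(e(1+Z/S)\big)^S$.
\end{lem}

\noindent
\textbf{Proof}: For (\textit{i}), delete the moves of all items outside $R$. For (\textit{ii}), a
pass is a word of length at most $2N$ in $a+b+1\le 2d-1$ letters, which we may pad with blanks. For
(\textit{iii}), two consecutive blocks of the input can be processed one after the other in each
pass. Hence $|\cS^k_{M+N}(D)|\ge|\cS_M^k(D)|\,|\cS_N^k(D)|$, and Fekete's lemma applies, as in
Arratia \cite{arratia}. Part (\textit{iv}) follows from $\binom ns\le(en/s)^s$.
\hfill$\Box$

\section{The Upper Bound}
\label{sec-upper}

We need some terminology for a set $R$ that carries two linear orders $<$ and $<'$. A nonempty
subset $P$ of $R$ is \emph{monotone} if, on $P$, the order $<'$ agrees with $<$ or with its reverse.
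The \emph{span} of $P$ in the order $<$ is $\{x\in R:\min P\le x\le\max P\}$, and its span in the
order $<'$ is defined in the same way.

\begin{defi}
A \emph{strand partition} of $R$ for $(<,<')$ is a partition of $R$ into monotone sets, called
\emph{strands}. It has \emph{depth at most $h$} if, in each of the two orders, every member of $R$
lies in the spans of at most $h$ strands.
\end{defi}

\begin{defi}
Suppose that the times of a pass are divided into intervals, called \emph{windows}. An item $x$ is
\emph{held} if $u(x)$ and $v(x)$ lie in different windows. An \emph{entry class} consists of all the
held items inserted at a given entry during a given window. An \emph{exit class} consists of all the
held items removed at a given exit during a given window. A \emph{bundle} is a nonempty intersection
of an entry class with an exit class.
\end{defi}

The bundles partition the held items. Our first step is to show that they are monotone and few.

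\begin{lem}
\label{lem-bundle}
Consider a pass whose times are divided into $W$ windows.
\\
(\textit{i}) Every bundle is monotone for the input and output orders.
\\
(\textit{ii}) Every item lies in the spans of at most $a$ bundles in the input order, and of at most
$b$ bundles in the output order.
\\
(\textit{iii}) There are at most $(a+b)W$ bundles.
\end{lem}

\noindent
\textbf{Proof}:
Items in a container never change places. Suppose that $x$, $y$, $z$ are in one container at the same
moment, with $y$ between $x$ and $z$. Suppose also that $x$ and $z$ leave by the same exit, $x$ being
the nearer to it. Then $z$ cannot leave while $y$ is present, and $y$ cannot use the other end while $z$
is present. So $y$ leaves by the same exit, after $x$ and before $z$. Reversing time gives the
corresponding statement for entries. Since windows are intervals, we obtain the following.
\begin{quote}
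$(*)$\quad If a held item ever lies in a container between two members of an entry class or of an exit
class, then it belongs to that class.
\end{quote}

The members of an entry class are all present at the end of their window, and they lie along the
container in their order of insertion. The members of an exit class are all present at the start of
their window, and they leave in order of their distance from the exit. On a bundle, therefore, the input
order and the output order are both the order along the container, read in one direction or the other.
This proves (\textit{i}).

By the preceding paragraph and $(*)$, a bundle is an interval of its entry class in the input order.
Hence the bundles within one entry class have disjoint spans in that order. If $x$ lies in the span of a
bundle, then $u(x)$ lies in the window in which that bundle is inserted, and this window has at most $a$
entry classes. The argument for the output order is the same, and (\textit{ii}) follows.

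For (\textit{iii}), consider a bundle $X\cap Y$, where $X$ is an entry class and $Y$ is an exit class.
Let $x$ be the last member of the bundle to leave. We claim that $x$ is the last member of $X$ to leave
or the last member of $Y$ to leave. If not, then some $y\in X$ and some $z\in Y$ leave after $x$. By the
choice of $x$ we have $y\notin Y$ and $z\notin X$; in particular $y\ne z$. Just before $x$ leaves, all
three items are in the container and $x$ is at an end. If $y$ lies between $x$ and $z$, then $(*)$ gives
$y\in Y$. If $z$ lies between $x$ and $y$, then $(*)$ gives $z\in X$. Both are impossible, so the claim
holds. Thus every bundle contains the last item to leave of some class. There are at most $aW+bW$
classes, and (\textit{iii}) follows.
\hfill$\Box$

\medskip

The next lemma describes how strand partitions behave over several passes.

\begin{lem}
\label{lem-compose}
Let $R$ be a set of items in a schedule. Suppose that for each $i=1,\ldots,m$, the set $R$ has a strand
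partition for $(<_{r+i-1},<_{r+i})$ with at most $n$ strands and depth at most $d$. Then $R$ has a strand
partition for $(<_r,<_{r+m})$ with at most $mnd^{m-1}$ strands and depth at most $d^m$.
\end{lem}

\noindent
\textbf{Proof}:
Let $\cP$ be a strand partition for $(<,<')$ of depth at most $h_1$, and let $\cQ$ be one for $(<',<'')$
of depth at most $h_2$. The nonempty sets $P\cap Q$, with $P\in\cP$ and $Q\in\cQ$, form a strand partition
for $(<,<'')$.

If $P\cap Q$ is nonempty, then the spans of $P$ and $Q$ in the order $<'$ meet. So the least member of one
of the two sets lies in the span of the other. Hence the new partition has at most $h_2|\cP|+h_1|\cQ|$
strands.

Now fix $x\in R$, and suppose that $x$ lies in the $<$-span of $P\cap Q$. Then $x$ lies in the $<$-span of
$P$, which leaves at most $h_1$ choices for $P$. Given $P$, let $y$ be the greatest member of $P$ with
$y\le x$. Then $y$ also lies in the $<$-span of $P\cap Q$. Since $y\in P$ and $P$ is monotone, $y$ lies in
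the $<'$-span of $P\cap Q$, and hence in that of $Q$. This leaves at most $h_2$ choices for $Q$. A symmetric
argument applies to $<''$, so the new partition has depth at most $h_1h_2$.

The lemma follows by induction on $m$, because $d\cdot mnd^{m-1}+d^mn=(m+1)nd^m$.
\hfill$\Box$

\bigskip

For the second step we must choose a scale. Fix integers $k$ and $t$ with $2\le t\le k$, put
\[ \beta\;:=\;2t^4d^{\,t}, \]
and let $N$ be a multiple of $\beta^t$. Consider a schedule of $k$ passes with $N$ items.

For $i\ge0$, the \emph{windows of order $i$} are the consecutive intervals of $\beta^i$ times, starting
from time 1. Each is contained in a window of order $i+1$. The \emph{level} of an item $x$ in a given pass
is the least $i$ such that $u(x)$ and $v(x)$ lie in the same window of order $i$. There are $kN$ pairs
consisting of an item and a pass. We can therefore choose $j\in\{1,\ldots,t\}$ such that
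\begin{equation}
\label{eq-medium}
   \hbox{at most $kN/t$ of these pairs have level $j$.}
\end{equation}
An item is \emph{short}, \emph{medium} or \emph{long} in a pass according as its level is less than, equal
to or greater than $j$. Set
\begin{equation}
\label{eq-param}
   A:=\beta^{j-1},\qquad \ell:=t^3d^{\,t}A,\qquad K:=N/\ell .
\end{equation}
Then $\beta^j=2t\ell$. Thus $K$ is an integer, and the times $1,\ldots,2N$ form exactly $K/t$ windows of
order $j$. The long items are the ones that are held with respect to these windows. A short item enters and
leaves within one window of order $j-1$, and such a window contains at most $A$ moves. The short items are
the part of the pass that is close to the diagonal.

For each $r$, divide the items into $K$ \emph{strips}, each consisting of $\ell$ items that are consecutive
in the order $<_r$. Number the strips in order, and let $s_r(x)\in\{1,\ldots,K\}$ be the strip containing
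$x$. Call a pair of integers $(r,m)$ \emph{admissible} if $r\ge0$, $1\le m\le t$ and $r+m\le k$. There are
at most $kt$ admissible pairs. The \emph{$(r,m)$-cell} of $x$ is the pair $(s_r(x),s_{r+m}(x))$.

\begin{prop}
\label{prop-cells}
For every admissible pair $(r,m)$ there is a set $R_{r,m}$ of at most $4d^mK$ items with the following
properties, where $\cM_{r,m}$ is the set of $(r,m)$-cells of the items in $R_{r,m}$.
\\
(\textit{i}) If $m=1$, then the $(r,m)$-cell of every item is in $\cM_{r,m}$.
\\
(\textit{ii}) Among the items that are not medium in any of the passes $r+1,\ldots,r+m$, at most $4N/t^2$
have their $(r,m)$-cell outside $\cM_{r,m}$.
\end{prop}

\noindent
\textbf{Proof}:
Suppose first that $m=1$. For this case only, we use a different set of windows. Cut the times of pass
$r+1$ just after each strip of $<_r$ has finished leaving the input, and just after each strip of $<_{r+1}$
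has finished reaching the output. This gives at most $2K$ windows. The items that leave the input during one
window belong to one strip of $<_r$, and the items that reach the output during it belong to one strip of
$<_{r+1}$. So the items that are not held occupy at most $2K$ cells, and each bundle occupies one cell. By
Lemma \ref{lem-bundle}(\textit{iii}), at most $2K(1+a+b)\le4dK$ cells are occupied. Let $R_{r,1}$ contain one
item from each of them. Then (\textit{i}) and (\textit{ii}) both hold.

Now suppose that $m\ge2$. Call an item \emph{regular} if it is not medium in any of the passes
$r+1,\ldots,r+m$. Say that two items \emph{collide} if, in one of these passes, both are short and their moves
lie in the same window of order $j-1$. Each item collides with at most $mA$ others. Let $R=R_{r,m}$ be a
maximal set of regular items, no two of which collide and no two of which have the same $(r,m)$-cell.

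Consider one of the $m$ passes. The short members of $R$ use different windows of order $j-1$, so their input
and output orders agree. We take them as one strand, if there are any. The other members of $R$ are long, and
we group them according to their bundles for the windows of order $j$. By Lemma \ref{lem-bundle}, this gives a
strand partition of $R$ with depth at most $1+\max(a,b)=d$ and with at most
\[ 1+(a+b)K/t\;\le\;2dK/t \]
strands. Since $m\le t$, Lemma \ref{lem-compose} now gives a strand partition of $R$ for $(<_r,<_{r+m})$ with
depth at most $d^m$ and at most $2d^mK$ strands.

In each of the orders $<_r$ and $<_{r+m}$ there are $K-1$ boundaries between strips. Say that a strand
\emph{crosses} a boundary if it has members on both sides. Its span then contains the last member of $R$
before the boundary, so each boundary is crossed by at most $d^m$ strands. When we go through a strand in the
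order $<_r$, we also go through it monotonically in the order $<_{r+m}$. Hence the number of cells that it
occupies is at most one more than the number of boundaries that it crosses. The members of $R$ have distinct
cells, and therefore
\[ |R|\;\le\;2d^mK+2(K-1)d^m\;\le\;4d^mK . \]

By the maximality of $R$, a regular item whose cell is not in $\cM_{r,m}$ collides with a member of $R$. By
Equation (\ref{eq-param}), the number of such items is at most
\[ mA|R|\;\le\;4td^{\,t}AK\;=\;4N/t^2 . \]
This proves (\textit{ii}).
\hfill$\Box$

\bigskip

The third step turns Proposition \ref{prop-cells} into a count.

\begin{prop}
\label{prop-count}
For all integers $k$ and $t$ with $2\le t\le k$,
\begin{equation}
\label{eq-count}
   L_k(D)\;\le\;d^{\,k}\,(2d)^{16k/t}\;t^{40k/t}\,\big(2t^4d^{\,t}\big)^{t}.
\end{equation}
\end{prop}

\noindent
\textbf{Proof}:
Let $N$ be a multiple of $\beta^t$. For each $\sigma\in\cS_N^k(D)$, fix a schedule that sorts it, a value of
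$j$ satisfying (\ref{eq-medium}), and sets $R_{r,m}$ as in Proposition \ref{prop-cells}. We shall bound the
number of permutations $\sigma$ with a given value of $j$. To do so we specify the sets $\cM_{r,m}$, then the
route of each item through the strips, and finally the order within each strip of $<_k$.

We count the sets $\cM_{r,m}$ in the manner of \cite{mp}, with one binomial coefficient for each coordinate
and an exponential factor for the pattern. Put $q=4d^{\,t}K$, and note that $K\le q\le4N/t^3$. The set
$\cM_{r,m}$ is determined by the following data:
\begin{itemize}
\item the number $\rho=|R_{r,m}|$, which is at most $q$;
\item the permutation $\patt_{r,r+m}(R_{r,m})$;
\item the number of members of $R_{r,m}$ in each strip of $<_r$ and in each strip of $<_{r+m}$.
\end{itemize}
By Lemma \ref{lem-basic}(\textit{i},\textit{ii}), the number of possibilities for $\cM_{r,m}$ is at most
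\[
   \sum_{\rho=0}^{q}\binom{\rho+K-1}{K-1}^2(2d)^{2m\rho}
   \;\le\;2^q\,16^q\,(2d)^{2tq}\;\le\;(2d)^{4tq},
\]
where we used $(2d)^{2t}\ge32$. There are at most $kt$ admissible pairs. Hence the number of possibilities for
the whole family $(\cM_{r,m})$ is at most
\begin{equation}
\label{eq-family}
   (2d)^{4kt^2q}\;\le\;(2d)^{16kN/t}.
\end{equation}

Next we define the \emph{route} of an item $x$. It is a sequence of \emph{jumps} that leads from $r=0$ to
$r=k$. Suppose that the route has reached $r<k$. Let $m$ be the largest integer with $0\le m\le\min(t,k-r)$
such that $x$ is not medium in any of the passes $r+1,\ldots,r+m$. If $m\ge1$ and the $(r,m)$-cell of $x$ is
in $\cM_{r,m}$, then the route jumps to $r+m$; we call this jump \emph{ordinary}. Otherwise the route jumps to
$r+1$. By Proposition \ref{prop-cells}(\textit{i}), every jump has the following property: if it starts at $r$
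and has length $m$, then the $(r,m)$-cell of $x$ is in $\cM_{r,m}$.

\smallskip
\textbf{Key Claim:} \textit{The $N$ routes together contain at most $S:=8kN/t$ jumps.}
\smallskip

To prove this, we consider four kinds of jump.
\begin{itemize}
\item There are at most $kN/t$ ordinary jumps of length $t$.
\item A shorter ordinary jump ends either at $k$ or just before a pass in which the item is medium. By
(\ref{eq-medium}), there are at most $N+kN/t$ of these.
\item A jump made because $m=0$ goes over a pass in which the item is medium. There are at most $kN/t$ of these.
\item Any other jump is made because the item is one of the exceptions in Proposition
\ref{prop-cells}(\textit{ii}), for an admissible pair $(r,m)$ where $r$ is the start of the jump. There are at
most $kt\cdot4N/t^2=4kN/t$ of these.
\end{itemize}
The total is at most $N+7kN/t$. Since $t\le k$, the Key Claim follows.

We now encode the routes, assuming that the family $(\cM_{r,m})$ is known. Let $\Delta_{r,m}(i)$ be the number
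of $i'$ such that $(i,i')\in\cM_{r,m}$. Consider a jump of the item $x$ that starts at $r$ and has length $m$.
List the values $i'$ with $(s_r(x),i')\in\cM_{r,m}$ in increasing order, numbering them from 0. Then
$s_{r+m}(x)$ appears in this list, with some number $n<\Delta_{r,m}(s_r(x))$. Write
\[ n\;=\;z\,d^m+p,\qquad 0\le p<d^m, \]
and record the triple $(m,p,z)$. We list these triples route by route, taking the items in the order $<_0$. The
strip $s_0(x)$ is determined by the position of $x$ in that order, and a route ends when its lengths add up to
$k$. So the list determines $s_k(x)$ for every $x$.

By the Key Claim, the sequence of lengths $m$ has at most $(t+1)^S$ possibilities. The lengths add up to $kN$.
Once they are given, the sequence of remainders $p$ therefore has at most
\begin{equation}
\label{eq-rem}
   \prod d^m\;=\;d^{\,kN}
\end{equation}
possibilities. It remains to count the quotients $z$. Each item makes at most one jump for each admissible pair,
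and each strip contains exactly $\ell$ items. Hence the sum of all the quotients is at most
\[
   \sum_{(r,m)}\;\sum_x\frac{\Delta_{r,m}(s_r(x))}{d^m}
   \;=\;\sum_{(r,m)}\frac{\ell\,|\cM_{r,m}|}{d^m}\;\le\;4ktN\;=\;\frac{t^2}{2}\,S .
\]
We pad the sequence of quotients with zeros to length $S$ and apply Lemma \ref{lem-basic}(\textit{iv}). The
lengths and the quotients together have at most
\begin{equation}
\label{eq-quot}
   \Big((t+1)\,e\,(1+t^2/2)\Big)^S\;\le\;t^{5S}\;=\;t^{40kN/t}
\end{equation}
possibilities, since $t\ge2$.

Finally, once $s_k(x)$ is known for every $x$, the permutation $\sigma$ is determined by the order of the items
within each strip of $<_k$. This has $(\ell!)^K\le\ell^N$ possibilities. We have $\ell\le\beta^t/(2t)$ for each of
the $t$ values of $j$, so the sum of $\ell^N$ over $j$ is at most $\beta^{tN}$. Combining this with Equations
(\ref{eq-family}), (\ref{eq-rem}) and (\ref{eq-quot}), we obtain
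\[
   |\cS_N^k(D)|\;\le\;(2d)^{16kN/t}\;d^{\,kN}\;t^{40kN/t}\;\beta^{tN}.
\]
Taking $N$th roots and letting $N\to\infty$ through multiples of $\beta^t$ gives Equation (\ref{eq-count}).
\hfill$\Box$

\section{The Lower Bound}
\label{sec-lower}

Here we construct sortable permutations by using each pass to merge $d$ blocks. The outcome is the following.

\begin{prop}
\label{prop-lower}
For every $k\ge0$, we have $L_k(D)\ge d^k$, and $\cS_N^k(D)=\cS_N$ whenever $N\le d^k$.
\end{prop}

We state two lemmas, deduce the proposition from them, and then give their proofs.

\begin{lem}
\label{lem-dual}
Let $D'$ be the device obtained from $D$ by interchanging entries and exits. Then
$|\cS_N^k(D')|=|\cS_N^k(D)|$ for all $N$ and $k$.
\end{lem}

\begin{lem}
\label{lem-merge}
Assume that $b=d-1$. There is a set $F\subseteq\{1,\ldots,d\}$, depending only on $D$, with the following property.
Suppose that the input consists of $d$ consecutive blocks, possibly empty. Suppose also that the $i$th block is
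decreasing if $i\in F$ and increasing if $i\notin F$. Then the input can be sorted in one pass.
\end{lem}

\noindent
\textbf{Proof of Proposition \ref{prop-lower}:}
By Lemma \ref{lem-dual} we may assume that $b\ge a$, so that $b=d-1$. We use induction on $k$. Zero passes sort only
the identity, so both assertions hold for $k=0$. Assume that they hold for $k$.

Cut a permutation of length at most $d^{k+1}$ into $d$ consecutive blocks of length at most $d^k$. By the inductive
hypothesis, $k$ passes can put any one block into any prescribed order. Processing the blocks one after the other in
each pass, we can arrange all of them as in Lemma \ref{lem-merge}. One more pass then completes the sorting.

Next, let $n\ge1$, and form a permutation of length $dn$ from $d$ blocks of length $n$. The values can be distributed
among the blocks in $(dn)!/(n!)^d$ ways. For $i\notin F$, give the $i$th block any pattern in $\cS_n^k(D)$. For
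$i\in F$, give it the complement of any such pattern, so that $k$ passes can make it decreasing. The resulting
permutations are distinct, and by Lemma \ref{lem-merge} they all lie in $\cS_{dn}^{k+1}(D)$. Thus
\[
   |\cS_{dn}^{k+1}(D)|\;\ge\;\frac{(dn)!}{(n!)^d}\;|\cS_n^k(D)|^d .
\]
Stirling's formula now gives $L_{k+1}(D)\ge d\,L_k(D)$, which completes the induction.
\hfill$\Box$

\medskip
\noindent
\textbf{Proof of Lemma \ref{lem-dual}:}
A schedule for $D$, run backwards in time, is a schedule for $D'$. Its initial order is the reverse of $<_k$, and its
final order is the reverse of $<_0$. Hence $\sigma\in\cS_N^k(D)$ if and only if the reverse-complement of
$\sigma^{-1}$ is in $\cS_N^k(D')$.
\hfill$\Box$

\medskip
\noindent
\textbf{Proof of Lemma \ref{lem-merge}:}
Choose one entry of each container. Take the containers in a fixed order, and insert into each one, at its chosen
entry, as many whole blocks as it has exits. This stores the first $b=d-1$ blocks. In a container with two exits, the
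two blocks lie side by side, one at each end. So every stored block can be removed at an exit of its own, independently
of the other blocks. It comes out reversed if that exit is the end at which it was inserted, and in its original order
otherwise. Let $F$ be the set of blocks that come out reversed. The last block is available in its original order by
means of bypasses. We now have $d$ increasing sequences, and we merge them by always sending the smallest remaining item
to the output.
\hfill$\Box$

\section{Conclusion}
\label{sec-conc}

We first prove Theorem \ref{thm-gen}(a). The lower bound in Equation (\ref{eq-gen}) is part of Proposition
\ref{prop-lower}. For the upper bound, let $k\ge2$ and put
\[ w=(k\log_2k)^{1/3},\qquad t=\lceil w\rceil . \]
Since $1<w\le k$, we have $2\le t\le k$ and $w\le t\le2w$. We also have $\log_d(2d)\le2$ and
$1\le\log_2t\le\min(\log_2k,\,t-1)$. Proposition \ref{prop-count} therefore gives
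\begin{align*}
   \log_dL_k(D)-k
   \;&\le\;\frac kt\,(32+40\log_2t)+t\,(1+4\log_2t+t)\\
   &\le\;\frac{72\,k\log_2k}{w}+5t^2\;\le\;92\,w^2 .
\end{align*}
This proves Equation (\ref{eq-gen}).

The first assertion of Theorem \ref{thm-gen}(b) is the other part of Proposition \ref{prop-lower}. For the second,
put $\Lambda=\lceil\log_dN\rceil$ and
\[
   k_N\;=\;\Big\lfloor\log_dN-100(\Lambda\log_2\Lambda)^{2/3}\Big\rfloor-3 .
\]
For all sufficiently large $N$ we have $2\le k_N\le\Lambda$, so Equation (\ref{eq-gen}) gives
$L_{k_N}(D)\le N/d^3\le N/8$. By Lemma \ref{lem-basic}(\textit{iii}) and the inequality $N!\ge(N/e)^N$,
\[
   |\cS_N^{k_N}(D)|\;\le\;(N/8)^N\;\le\;2^{-N}N!\,.
\]
Since $\Lambda\le\lceil\log_2N\rceil$, there is an absolute constant $C$ such that
$k_N\ge\log_dN-C(\log N\log\log N)^{2/3}$ for all large $N$. The sets $\cS_N^k(D)$ increase with $k$, and part (b)
follows.

Lastly, let $D$ be a single stack, so that $d=2$. In a line of $k$ stacks, the items enter each stack after the first
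in the order in which they left the previous one. So any run of the line gives a schedule of $k$ passes. Conversely,
given a schedule, replace each bypass by a push and a pop. The line can then carry out the schedule: whenever a stack is
due to receive an item, run the preceding stack up to its next pop. Hence $\cS_N^k=\cS_N^k(D)$, and Theorem
\ref{thm-main} is the case $d=2$ of Theorem \ref{thm-gen}.

\end{document}
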